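\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RG}{\textsf{Restricted Group SNDP}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\load}{\operatorname{load}}
\newcommand{\iso}{\operatorname{iso}}
\newcommand{\dfc}{\operatorname{def}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\En}{\mathcal{E}}

\title{Steiner Metrics for Survivable Network Design:\\
Group Connectivity in General Graphs for Every $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \RG, the input is an undirected $n$-vertex graph with edge costs, a root $r$, and groups of vertices $S_1,\dots,S_h$ with demands $k_1,\dots,k_h$. One must buy a cheapest subgraph in which some vertex of each $S_i$ has $k_i$ edge-disjoint paths to $r$. Polylogarithmic approximations were known for demands at most $2$ and, in time $n^{f(k,w)}$, for demands at most $k$ in graphs of treewidth $w$ [Chalermsook et al., APPROX 2018].

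We give a polynomial-time $O(\log^{12}n\log h)$-approximation in general graphs when all demands equal $k$. Here $k$ is part of the input, and the ratio does not depend on it. With $q$ distinct demands the ratio grows by a factor $q$.

The algorithm comes from an embedding theorem. For every graph, root and $k$, we compute one metric on the vertices such that, for all terminal sets $R$ simultaneously, the cost of $k$-edge-connecting $R$ to the root is within a factor $O(\log^{10}n)$ of the cost of a Steiner tree on $R$ and the root. The metric is read off a single dual solution of the cut relaxation that is nearly optimal for every $R$. Further consequences are probabilistic tree embeddings, an approximation for the quota problem, and cross-monotonic cost shares, all with polylogarithmic loss for every $k$.
\end{abstract}

\section{Introduction}

The \emph{survivable network design problem} (\textsf{SNDP}) asks for a cheapest subgraph in which given pairs of vertices are joined by given numbers of edge-disjoint paths. Jain's algorithm approximates it within a factor $2$~\cite{Jain01}. Much less is known when the algorithm must also \emph{choose} the vertices that it serves.

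The basic problem of this kind is \emph{Group Steiner Tree} (\textsf{GST}), in which one vertex from each of $h$ groups must be connected to a root. It has an $O(\log^2n\log h)$-approximation~\cite{GKR00,FRT04}, because the cost of a Steiner tree depends only on a metric, and metrics embed into trees. The fault-tolerant version is \RG. We are given a graph $G=(V,E)$ with edge costs, a root $r$, groups $S_1,\dots,S_h\subseteq V$ and demands $k_1,\dots,k_h$. The solution must contain, for each $i$, $k_i$ edge-disjoint paths from $r$ to a single vertex of $S_i$. In the \emph{relaxed} variant these paths may end at different vertices of $S_i$.

Shortest-path distances say little about disjoint paths, so the approach to \textsf{GST} does not carry over. For demands at most $2$, an $\tilde O(\log^4n)$-approximation is known~\cite{GKR10,KKN12}. Chalermsook, Das, Even, Laekhanukit and Vaz~\cite{CDELV18} obtained the ratio $O(\log n\log h)$ in time $n^{f(k,w)}$, where $w$ is the treewidth and $k$ is the largest demand. For general graphs we know of no published non-trivial approximation, even for $k=3$. The following question is posed in~\cite{CDELV18}.

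\begin{quote}
For which connectivity demands, and on which graphs, can \RG\ be approximated within a polylogarithmic factor?
\end{quote}

For edge costs and a common demand $k$, we show that the answer is every $k$ and every graph. The reason is that rooted $k$-edge-connectivity is, up to polylogarithmic factors, a Steiner tree problem in a suitable metric.

\subsection{Related Work}

For the relaxed variant, Chalermsook, Grandoni and Laekhanukit~\cite{CGL15} gave a bicriteria algorithm. Chen, Laekhanukit, Liao and Zhang~\cite{CLLZ22} then gave a true approximation with ratio polynomial in $k$, $\log n$ and $\log h$. Neither algorithm forces the paths of a group to share an endpoint.

The work closest in spirit to ours is by Gupta, Krishnaswamy and Ravi. They use low-stretch spanning trees as backbones for selection problems with $k=2$~\cite{GKR10}, and for online \textsf{SNDP}, where the ratio is linear in $k$~\cite{GKR12}. Lau et al.~\cite{LNSS09} and Chekuri and Korula~\cite{CK08} gave polylogarithmic approximations for $2$-connecting a prescribed number of terminals.

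\subsection{Hardness of Group Connectivity}

A polylogarithmic loss is unavoidable: under a standard complexity assumption, \textsf{GST} has no $\log^{2-\epsilon}n$-approximation~\cite{HK03}. The assumption of edge costs is also needed, since with vertex costs \RG\ is Label-Cover hard already for $k=2$~\cite{KKN12,CDELV18}.

With edge costs, the relaxed variant is Label-Cover hard for large demands, and it is hard to approximate within a fixed power of $k$~\cite{CGL15}. This holds for a common demand as well~\cite{CLLZ22}. It is remarked in~\cite{CDELV18}, without a construction, that the hardness in terms of $k$ extends to the restricted variant, and the authors expect the restricted variant to be the harder one. For a large common demand, our result shows the opposite.

\subsection{Our Results \& Techniques}

\begin{theorem}\label{thm:group}
\RG\ with edge costs and edge-disjoint paths has a randomized polynomial-time $O(q\log^{12}n\log h)$-approximation in general graphs, where $q$ is the number of distinct values among $k_1,\dots,k_h$.
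\end{theorem}

\paragraph{Steiner metrics:}
Fix $G$, the costs $c$, the root $r$ and an integer $k\ge1$. A subgraph \emph{$k$-connects} $R$ if each vertex of $R$ has $k$ edge-disjoint paths to $r$ in it. Let $U\subseteq V\setminus\{r\}$ be the set of vertices that $G$ itself $k$-connects. For $R\subseteq U$, let $\opt(R)$ be the least cost of a subgraph that $k$-connects $R$. For a metric $d$ on $V$ (zero distances are allowed), let $\st_d(R)$ be the least length of a Steiner tree on $R\cup\{r\}$. Our main theorem is the following.

\begin{theorem}\label{thm:metric}
Given $G,c,r$ and $k$, a deterministic polynomial-time algorithm computes a metric $d$ on $V$ such that
\[
\opt(R)\;\le\;\st_d(R)\;\le\;O(\log^{10}n)\cdot\opt(R)\qquad\text{for all }R\subseteq U .
\]
Given $R$, a subgraph of cost at most $\st_d(R)$ that $k$-connects $R$ can be found in polynomial time.
\end{theorem}

The metric must depend on the root. On a unit-cost $n$-cycle, every set of two or more vertices costs exactly $n$ to $2$-connect internally. But a metric with all distances at least $n$ has spanning trees of length at least $n(n-1)$.

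\paragraph{One dual solution for all terminal sets:}
Let $\delta(S)$ be the set of edges leaving $S$. A \emph{cut} is a pair $(S,F)$ with $S\subseteq V\setminus\{r\}$, $F\subseteq\delta(S)$ and $|F|<k$. If $S$ meets $R$, then a subgraph that $k$-connects $R$ has at least $k-|F|$ edges in $\delta(S)\setminus F$. For a non-negative weighting $y$ of the cuts, put
\[
\load_y(e)=\sum_{(S,F):\,e\in\delta(S)\setminus F}y(S,F),\qquad
\val_y(R)=\sum_{(S,F):\,S\cap R\ne\emptyset}(k-|F|)\,y(S,F).
\]
Call $y$ \emph{feasible} if $\load_y(e)\le c_e$ for every edge. In that case $\val_y(R)\le\opt(R)$ for all $R\subseteq U$, by weak duality.

\begin{theorem}\label{thm:dual}
There is $\alpha=O(\log^{10}n)$ for which the following holds. A deterministic polynomial-time algorithm computes a feasible $y$ with $\opt(R)\le\alpha\val_y(R)$ for all $R\subseteq U$. Given $R$, a subgraph of cost at most $\alpha\val_y(R)$ that $k$-connects $R$ can be found in polynomial time.
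\end{theorem}

In particular, $\opt$ is approximated by a coverage function, which is submodular. A superconstant loss is necessary for this even when $k=1$~\cite{BBLM23}.

\begin{corollary}\label{cor:apps}
The following hold for every $k$.
\begin{enumerate}
\item[(a)] One can sample in polynomial time an edge-weighted tree $\mathcal T$ containing $V$ such that, for all $R\subseteq U$, the subtree spanning $R\cup\{r\}$ always has weight at least $\opt(R)$, and has expected weight $O(\log^{11}n)\opt(R)$.
\item[(b)] The problem of $k$-connecting at least $p$ vertices of a given set at minimum cost has an $O(\log^{10}n)$-approximation.
\item[(c)] The function $\opt$ has polynomial-time computable cross-monotonic cost shares whose sum over $R$ lies between $\opt(R)/O(\log^{10}n)$ and $\opt(R)$.
\end{enumerate}
\end{corollary}

In (b), intermediate vertices need not be $k$-connected. This differs from the $(k,\lambda)$-subgraph problem of~\cite{LNSS09}, in which the whole subgraph must be highly connected.

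\paragraph{Technical overview:}
We study the \emph{marginal} costs of the $k$ paths, one price $\theta$ at a time. The dual of the resulting minimum-cost flow problem is a vertex potential, and there is a least optimal one. Least potentials define an asymmetric distance. It satisfies the triangle inequality, and also a second inequality that we call \emph{confluence}: if two vertices are close to a common vertex, then one of them is close to the other. Neither inequality involves $k$.

These inequalities allow a recursive decomposition of $U$. In each step we turn $O(\log n)$ vertices into sinks and split the rest into well-separated parts of at most half the size. The cost of any terminal set can be charged to the parts that it meets. A sampling argument then pays for all the parts with one dual solution. Finally, the cuts of this dual solution define the metric.

Several ingredients are borrowed. Uncrossing of potentials is standard in discrete convex analysis~\cite{Murota03}. Our disjointness property is a version, with costs, of the isolating cuts lemma~\cite{LP20,AKT21}. The choice of sinks adapts the pivot argument for Gomory--Hu trees in~\cite{AKT21}. We also use region growing~\cite{Awerbuch85}, sampling at geometric rates as in Bourgain's embedding~\cite{Bourgain85}, and a greedy ordering of terminals of the kind used in~\cite{ChK08}.

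We do not treat vertex-disjoint paths, and we leave open whether the factor $q$ in Theorem~\ref{thm:group} can be removed.

\paragraph{Organization:}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:pot} introduces least potentials. Section~\ref{sec:dual} proves Theorem~\ref{thm:dual}, and Section~\ref{sec:alg} derives the other results. Sections~\ref{app:pot} and~\ref{app:split} contain the deferred proofs.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Conventions:}
Costs are non-negative integers and $h\ge2$. The graph is simple; parallel edges can be subdivided first. We may therefore assume $k<n$. Put $\ell=\lceil\log_2n\rceil+1$ and $x_+=\max\{x,0\}$. We write $u$ for $\{u\}$, and $R-u+r$ for $(R\setminus\{u\})\cup\{r\}$. The symbols $\wedge$ and $\vee$ denote pointwise minimum and maximum.

\paragraph{Marginal costs:}
For disjoint nonempty sets $C,Z\subseteq V$, let $\varphi_j(C,Z)$ be the least cost of $j$ edge-disjoint paths from $C$ to $Z$. The marginal costs $\mu_j=\varphi_j-\varphi_{j-1}$ are nondecreasing in $j$~\cite{AMO93}. If $j$ such paths do not exist, both $\varphi_j$ and $\mu_j$ are $\infty$. For a \emph{price} $\theta>0$, define
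\[
\lambda_\theta(C,Z)=|\{j\ge1:\mu_j<\theta\}|,\qquad
\dfc_\theta(C,Z)=|\{j\le k:\mu_j\ge\theta\}|=(k-\lambda_\theta(C,Z))_+ .
\]

\paragraph{Isolation cost:}
For $R\subseteq U$, let $\iso(R)=\sum_{u\in R}\varphi_k(u,R-u+r)$.

\begin{lemma}\label{lem:greedy}
Given $R\subseteq U$, one can find in polynomial time a subgraph $H$ that $k$-connects $R$ and satisfies $c(H)\le\ell\cdot\max_{R'\subseteq R}\iso(R')$.
\end{lemma}

\begin{proof}
Let $R_{|R|}=R$. For $t=|R|,\dots,1$, choose $u_t\in R_t$ minimizing $\varphi_k(u_t,R_t-u_t+r)$, buy the corresponding $k$ paths, and put $R_{t-1}=R_t-u_t$. Step $t$ costs at most $\iso(R_t)/t$, and $\sum_{t\le n}1/t\le\ell$.

Suppose that $S$ meets $R$ and $r\notin S$. Let $t$ be the least index with $u_t\in S$. The paths bought in step $t$ end in $\{r,u_1,\dots,u_{t-1}\}$, which is outside $S$. So $H$ has $k$ edges in $\delta(S)$, and Menger's theorem applies.
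\end{proof}

\section{Key Concept: Least Potentials}\label{sec:pot}

\paragraph{Intuition:}
When $k=1$, dual solutions are built from balls around terminals. For larger $k$, a ball must be allowed to stop at a few edges that the flow saturates. The level sets of an optimal potential are balls of this kind.

\paragraph{Potentials:}
A \emph{$\theta$-potential} for $(C,Z)$ is a function $\pi:V\to[0,\theta]$ that equals $\theta$ on $C$ and $0$ on $Z$. The \emph{energy} of a function $\pi:V\to\mathbb R$ is
\[
\En(\pi)=\sum_{ab\in E}\bigl(|\pi(a)-\pi(b)|-c_{ab}\bigr)_+ .
\]
An edge is \emph{steep} for $\pi$ if its term in this sum is positive. A $\theta$-potential is \emph{optimal} if it has minimum energy. Among the optimal $\theta$-potentials for $(C,Z)$ there is a pointwise least one, which can be computed in polynomial time. We denote it by $\pi_{C,Z}$; the price will be clear from the context. This fact and the next two lemmas are proved in Section~\ref{app:pot}.

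\begin{lemma}\label{lem:levels}
Let $\pi$ be an optimal $\theta$-potential for $(C,Z)$.
\begin{enumerate}
\item[(a)] For $0\le t<\theta$, at most $\lambda_\theta(C,Z)$ steep edges leave the set $\{\pi>t\}$.
\item[(b)] Let $C',Z'$ be nonempty sets with $\min_{C'}\pi-\max_{Z'}\pi\ge\theta'>0$. Then $\lambda_{\theta'}(C',Z')\le\lambda_\theta(C,Z)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:uncross}
Let $\pi=\pi_{C,Z}$ and $\sigma=\pi_{C',Z'}$ be taken at the same price $\theta$, and let $0\le a\le\theta$.
\begin{enumerate}
\item[(a)] If $Z'\subseteq Z$ and $\sigma\ge\theta-a$ on $C$, then $\pi\le\sigma+a$.
\item[(b)] If $\pi\le\theta-a$ on $C'$ and $\sigma\le\theta-a$ on $C$, then $\pi+\sigma\le2\theta-a$.
\end{enumerate}
\end{lemma}

\paragraph{An asymmetric distance:}
For a nonempty set $Z$ of \emph{sinks}, $u\notin Z$ and $w\in V$, put
\[
\rho_Z(u,w)=\theta-\pi_{u,Z}(w).
\]

\begin{corollary}\label{cor:geometry}
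The following hold at every price $\theta$, for $u,v\notin Z$ and $w\in V$.
\begin{description}
\item[Monotonicity:] If $Z\subseteq Z^+$ and $u\notin Z^+$, then $\rho_Z(u,w)\le\rho_{Z^+}(u,w)$.
\item[Triangle inequality:] $\rho_Z(v,w)\le\rho_Z(v,u)+\rho_Z(u,w)$.
\item[Confluence:] $\min\{\rho_Z(u,v),\rho_Z(v,u)\}\le\rho_Z(u,w)+\rho_Z(v,w)$.
\item[Disjointness:] If $C\subseteq Z'$ and $C'\subseteq Z$, then $\{\pi_{C,Z}>\theta/2\}$ and $\{\pi_{C',Z'}>\theta/2\}$ are disjoint.
\end{description}
\end{corollary}

\begin{proof}
For monotonicity, apply Lemma~\ref{lem:uncross}(a) to $\pi_{u,Z^+}$ and $\pi_{u,Z}$ with $a=0$. For the triangle inequality, apply it to $\pi_{u,Z}$ and $\pi_{v,Z}$ with $a=\rho_Z(v,u)$. Confluence is Lemma~\ref{lem:uncross}(b) for $\pi_{u,Z}$ and $\pi_{v,Z}$ with $a=\min\{\rho_Z(u,v),\rho_Z(v,u)\}$. Disjointness is Lemma~\ref{lem:uncross}(b) with $a=\theta$.
\end{proof}

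\paragraph{A first application: disjoint clusters.}
Clusters that are expensive to connect to one another can share the edge costs with almost no loss.

\begin{lemma}\label{lem:clusters}
Let $C_1,\dots,C_p\subseteq V-r$ be disjoint and nonempty, and let $Z_i=\{r\}\cup\bigcup_{j\ne i}C_j$. Suppose that $\dfc_\theta(C_i,Z_i)\ge D\ge1$ for every $i$. Then one can compute in polynomial time a weighting $y$ such that, for all $e$ and $R$,
\[
\load_y(e)\le2\min\{c_e,\theta\},\qquad
\val_y(R)\ge\frac{\theta D}{2}\,\bigl|\{i:C_i\cap R\ne\emptyset\}\bigr| .
\]
\end{lemma}

\begin{proof}
Let $\sigma_i=\pi_{C_i,Z_i}$. For $t\in[\theta/2,\theta)$, let $S_{i,t}=\{\sigma_i>t\}$, and let $F_{i,t}$ consist of the edges of $\delta(S_{i,t})$ that are steep for $\sigma_i$. We have $C_i\subseteq S_{i,t}\subseteq V-r$, and $|F_{i,t}|\le k-D$ by Lemma~\ref{lem:levels}(a). Let $y(S,F)$ be the sum over $i$ of the measure of $\{t:(S_{i,t},F_{i,t})=(S,F)\}$. The support has at most $pn$ cuts, and the bound on $\val_y$ is immediate.

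Index $i$ loads an edge $e$ only if $e$ is not steep for $\sigma_i$, and only for $t$ between the values of $\sigma_i$ at the ends of $e$. So it contributes at most $\min\{c_e,\theta\}$. It contributes nothing unless an end of $e$ lies in $\{\sigma_i>\theta/2\}$. By disjointness, this happens for at most two indices.
\end{proof}

\section{Extension to All Terminal Sets}\label{sec:dual}

We now prove Theorem~\ref{thm:dual}. In Sections~\ref{sec:layers} and~\ref{sec:pay} the price $\theta$ is fixed, the costs may be any non-negative rationals, and
\[
\gamma=\frac{\theta}{24\ell^2}.
\]
Section~\ref{sec:prices} combines the prices. Every construction in this section takes deterministic polynomial time.

\subsection{Layers}\label{sec:layers}

A \emph{node} is a pair $(T,Z)$ with $r\in Z$ and $\emptyset\ne T\subseteq U\setminus Z$. The next lemma is proved in Section~\ref{app:split}.

\begin{lemma}[Splitting]\label{lem:split}
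Given a node $(T,Z)$, one can compute a set $N\subseteq T$ with $|N|\le\ell$ and disjoint nonempty sets $T_1,\dots,T_p\subseteq T\setminus N$ (possibly $p=0$) such that:
\begin{enumerate}
\item[(i)] $|T_i|\le|T|/2$ for every $i$;
\item[(ii)] $\rho_{Z\cup N}(u,w)\ge\gamma$ whenever $u\in T_i$, $w\in T_j$ and $i\ne j$;
\item[(iii)] at most $|T|/(2\ell)$ vertices of $T\setminus N$ belong to no $T_i$.
\end{enumerate}
\end{lemma}

A \emph{layer} is a family of nodes such that any two distinct members $(T,Z)$ and $(T',Z')$ satisfy
\begin{equation}\label{eq:sep}
T\cap T'=\emptyset\qquad\text{and}\qquad\rho_Z(u,w)\ge\gamma\quad\text{for all }u\in T,\ w\in T'.
\end{equation}

\begin{lemma}\label{lem:layers}
One can compute at most $\ell^2$ layers with the following property. Let $R\subseteq U$, and let $(A_u)_{u\in R}$ be pairwise disjoint sets with $u\in A_u\subseteq V-r$. Then each $u\in R$ can be assigned to a node $(T,Z)$ of one of the layers, with $u\in T$ and $Z\cap A_u=\emptyset$, so that no node receives more than $\ell$ vertices.
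\end{lemma}

\begin{proof}
For a nonempty set $U'\subseteq U$, grow a tree of nodes from $(U',\{r\})$. At a node $(T,Z)$, apply Lemma~\ref{lem:split} and create the children $(T_i,Z\cup N)$. The vertices of $N$ are \emph{selected} at this node, and the vertices counted in (iii) are \emph{discarded}.

By (i), the tree has at most $\ell$ levels. Each level is a layer. Indeed, two of its nodes descend from different children of their lowest common ancestor, and sink sets only grow along the tree. So \eqref{eq:sep} follows from (ii) and monotonicity. By (iii), at most $|U'|/2$ vertices are discarded in total, and all the others are selected.

Start with $U'=U$, and repeat with the discarded vertices as the new $U'$. After at most $\ell$ trees, every vertex of $U$ has been selected.

For $u\in R$, consider the path from the top of a tree to the node at which $u$ is selected. Assign $u$ to the first node $(T,Z)$ on this path whose set $N$ meets $A_u$. Such a node exists because $u\in A_u$. The set $Z$ consists of $r$ and the vertices selected earlier on the path, so it avoids $A_u$. Since the sets $A_u$ are disjoint, a node receives at most $|N|\le\ell$ vertices.
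\end{proof}

\subsection{Paying for a Layer}\label{sec:pay}

\begin{lemma}\label{lem:pay}
Given a layer $\mathcal L$ and an integer $D\ge1$, one can compute a weighting $y$ with $\load_y(e)\le2\min\{c_e,\theta\}$ for all $e$, such that for all $R\subseteq U$,
\[
\val_y(R)\ge\Omega\Bigl(\frac{\theta D}{\ell^4}\Bigr)\cdot
\bigl|\{(T,Z)\in\mathcal L:\ \dfc_\theta(u,Z)\ge D\text{ for some }u\in T\cap R\}\bigr| .
\]
\end{lemma}

\begin{proof}
For a vertex $v$ that lies in a node of $\mathcal L$, write $Z(v)$ for the sink set of that node. Let $W$ be the set of these vertices that have $\dfc_\theta(v,Z(v))\ge D$. Put $\beta=\gamma/(3\ell)$. For $u\in W$ and $0\le i\le2\ell$, define
\[
\In_i(u)=\{v\in W:\rho_{Z(v)}(v,u)\le i\beta\}.
\]
This set contains $u$. Since $i\beta<\gamma$, condition \eqref{eq:sep} shows that it lies within the node of $u$.

\emph{Random clusters.}
Choose $i\in\{0,\dots,2\ell-1\}$ and $s\in\{1,\dots,\ell\}$ uniformly and independently. Then choose $P\subseteq W$ so that the events $v\in P$ are pairwise independent and each has probability $2^{-s}$. For $v\in P$, let
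\[
C_v=\{u\in W:\ v\in\In_i(u)\text{ and }\In_{i+1}(u)\cap P=\{v\}\}.
\]
The nonempty sets $C_v$ are the clusters. They are disjoint, and each lies within one node.

\emph{The clusters are expensive to connect.}
Let $Z_v$ consist of $r$ and all clusters other than $C_v$. The potential $\pi_{v,Z(v)}$ is at least $\theta-i\beta$ on $C_v$. If $u$ is in another cluster, then $v\notin\In_{i+1}(u)$. Hence this potential is at most $\theta-(i+1)\beta$ on $Z_v$. Lemma~\ref{lem:levels}(b) gives
\[
\lambda_\beta(C_v,Z_v)\le\lambda_\theta(v,Z(v))\le k-D .
\]
So Lemma~\ref{lem:clusters} applies at price $\beta$. Let $y$ be the expectation of the weighting that it produces. The load bound follows.

\emph{Each $u\in W$ is clustered with probability at least $1/(32\ell)$.}
The sizes $|\In_i(u)|$ are nondecreasing and lie between $1$ and $n<2^\ell$. So at least half of the choices of $i$ satisfy $|\In_{i+1}(u)|\le2|\In_i(u)|$. Fix such an $i$ and let $a=|\In_{i+1}(u)|$. With probability $1/\ell$, the value $p=2^{-s}$ satisfies $1/4<ap\le1/2$. In that case pairwise independence shows that $u$ is clustered with probability at least
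\[
|\In_i(u)|\,\bigl(p-(a-1)p^2\bigr)\ge\frac a2\cdot\frac p2\ge\frac1{16}.
\]

Now pick one vertex of $R\cap W$ from every node counted in the statement. Those that are clustered lie in different clusters. So each counted node adds at least $\frac{\beta D}{2}\cdot\frac1{32\ell}=\Omega(\theta D/\ell^4)$ to $\val_y(R)$.

Finally, the expectation can be computed exactly. Identify $W$ with a subset of the field with $2^\ell$ elements, choose field elements $a_0,a_1$ uniformly, and let $P$ contain $v$ when the first $s$ bits of $a_1v+a_0$ are zero. There are $O(\ell^2n^2)$ outcomes in all.
\end{proof}

\begin{lemma}\label{lem:oneprice}
One can compute a weighting $y_\theta$ with $\load_{y_\theta}(e)\le2\ell^3\min\{c_e,\theta\}$ for all $e$, such that for all $R\subseteq U$,
\[
\val_{y_\theta}(R)\ge\Omega\Bigl(\frac\theta{\ell^5}\Bigr)\sum_{u\in R}\dfc_{2\theta}(u,R-u+r).
\]
\end{lemma}

\begin{proof}
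Add the weightings of Lemma~\ref{lem:pay} over the layers of Lemma~\ref{lem:layers} and over $D=1,2,4,\dots$ with $D\le k$. There are at most $\ell^3$ terms, which gives the load bound. The powers of two that do not exceed a positive integer sum to at least that integer. Therefore
\begin{equation}\label{eq:nodes}
\val_{y_\theta}(R)\ge\Omega\Bigl(\frac\theta{\ell^4}\Bigr)\sum_{(T,Z)}\ \max_{u\in T\cap R}\dfc_\theta(u,Z),
\end{equation}
where the sum runs over the nodes of all layers and an empty maximum is $0$.

For $u\in R$, let $\pi_u$ be the least optimal $2\theta$-potential for $(u,R-u+r)$, and let $A_u=\{\pi_u>\theta\}$. These sets avoid $r$, and they are pairwise disjoint by Corollary~\ref{cor:geometry}. Assign the vertices of $R$ to nodes as in Lemma~\ref{lem:layers}. If $u$ is assigned to $(T,Z)$, then $\pi_u(u)=2\theta$ and $\pi_u\le\theta$ on $Z$. Lemma~\ref{lem:levels}(b) gives $\dfc_\theta(u,Z)\ge\dfc_{2\theta}(u,R-u+r)$. Each node receives at most $\ell$ vertices, so the claim follows from \eqref{eq:nodes}.
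\end{proof}

\subsection{Combining the Prices}\label{sec:prices}

\begin{proof}[Proof of Theorem~\ref{thm:dual}]
Let $\theta$ range over the powers of two in $[1/4,c(E)]$. Their number is polynomial in the input length. For each $\theta$, put $c^\theta_e=c_e$ if $c_e\ge\theta/n^2$, and $c^\theta_e=0$ otherwise. Let $y_\theta$ be given by Lemma~\ref{lem:oneprice} for the costs $c^\theta$, and define
\[
y=\frac1{6\ell^4}\sum_\theta y_\theta .
\]

\emph{Feasibility.}
Consider $\sum_\theta\min\{c_e^\theta,\theta\}$. The prices $\theta\le c_e$ contribute at most $2c_e$. There are at most $2\log_2n+1$ prices in $(c_e,n^2c_e]$, and each contributes $c_e$. Larger prices contribute nothing. The sum is thus at most $3\ell c_e$, and $\load_y(e)\le c_e$.

\emph{Value.}
Let $u\in R'\subseteq U$, and let $\mu_1,\dots,\mu_k$ be the marginal costs of $(u,R'-u+r)$ under $c$. They are integers between $0$ and $c(E)$. Passing from $c$ to $c^\theta$ lowers each $\varphi_j$ by an amount between $0$ and $\theta/2$. Hence it lowers each $\mu_j$ by at most $\theta/2$.

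If $\mu_j>0$, one of our prices satisfies $4\theta\le\mu_j<8\theta$. For this price the $j$th marginal cost under $c^\theta$ is at least $2\theta$. Writing $\dfc^{\,\theta}$ for $\dfc$ under $c^\theta$, we obtain
\[
\sum_\theta\theta\cdot\dfc^{\,\theta}_{2\theta}(u,R'-u+r)\ge\frac18\sum_{j\le k}\mu_j=\frac18\,\varphi_k(u,R'-u+r).
\]
Summing over $u\in R'$ and using Lemma~\ref{lem:oneprice} gives $\val_y(R')\ge\Omega(\ell^{-9})\iso(R')$. Since $\val_y$ is monotone, the subgraph of Lemma~\ref{lem:greedy} costs at most
\[
\ell\cdot\max_{R'\subseteq R}\iso(R')\le O(\ell^{10})\val_y(R).\qedhere
\]
\end{proof}

\section{Algorithms for \RG}\label{sec:alg}

We first turn the dual solution into a metric, and then run a \textsf{GST} algorithm in that metric.

\paragraph{The metric:}
Say that $S$ \emph{separates} $u$ and $v$ if it contains exactly one of them. For a feasible $y$, define
\[
d_y(u,v)=\sum_{(S,F):\ S\text{ separates }u,v}(k-|F|)\,y(S,F).
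\]
This is a non-negative combination of cut metrics. We use the following bound of Goemans and Bertsimas~\cite{GB93}. Let $d$ be a metric on $V$ and let $Q\subseteq V$. Let $x$ be a non-negative weighting of vertex pairs that puts weight at least $1$ across every set separating two vertices of $Q$. Then a minimum spanning tree of $Q$ has length at most $2\sum_{ab}x_{ab}\,d(a,b)$.

\begin{lemma}\label{lem:metric}
For every feasible $y$ and every $R\subseteq U$, we have $\val_y(R)\le\st_{d_y}(R)\le2\opt(R)$.
\end{lemma}

\begin{proof}
A tree that contains $R$ and $r$ crosses every set $S\subseteq V-r$ that meets $R$. This gives the first inequality.

For the second, define $d_R$ in the same way as $d_y$, using only the cuts with $S\cap R\ne\emptyset$. The omitted cuts separate no two vertices of $R+r$, so $d_R$ and $d_y$ agree on $R+r$. Let $H$ be an optimal subgraph for $R$. Giving weight $1/k$ to each edge of $H$ satisfies the hypothesis above with $Q=R+r$. Hence
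\[
\st_{d_y}(R)\le\frac2k\sum_{ab\in H}d_R(a,b)
=\frac2k\sum_{(S,F):\,S\cap R\ne\emptyset}y(S,F)\,(k-|F|)\,|H\cap\delta(S)| .
\]
For a cut in this sum, let $m=|(H\cap\delta(S))\setminus F|$. Since $m\ge k-|F|$,
\[
(k-|F|)\,|H\cap\delta(S)|\le(k-|F|)\,|F|+(k-|F|)\,m\le m|F|+(k-|F|)\,m=km .
\]
Thus $\st_{d_y}(R)\le2\sum_{e\in H}\load_y(e)\le2c(H)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:metric}]
Take $y$ and $\alpha$ from Theorem~\ref{thm:dual}, and put $d=\alpha d_y$. By Lemma~\ref{lem:metric}, the subgraph found for $R$ in Theorem~\ref{thm:dual} costs at most $\alpha\val_y(R)\le\st_d(R)\le2\alpha\opt(R)$.
\end{proof}

\paragraph{Algorithm:}
Discard the groups that contain $r$. For each distinct demand $k$, do the following.
\begin{enumerate}
\item Compute $U$ and the metric $d$ of Theorem~\ref{thm:metric}.
\item Run the $O(\log^2n\log h)$-approximation for \textsf{GST}~\cite{GKR00,FRT04} in $(V,d)$, with root $r$ and the groups $S_i\cap U$ for which $k_i=k$.
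\item Let $R$ contain one vertex of the resulting tree from each of these groups, and buy the subgraph that Theorem~\ref{thm:metric} provides for $R$.
\end{enumerate}
Output the union of the subgraphs bought.

\begin{proof}[Proof of Theorem~\ref{thm:group}]
The output is feasible by construction. Let $\mathrm{OPT}$ be the optimum and fix a demand $k$. An optimal solution $k$-connects a set $R^*\subseteq U$ that meets all groups of demand $k$. So the instance in Step~2 has a solution of length $\st_d(R^*)\le O(\log^{10}n)\,\mathrm{OPT}$. The subgraph bought in Step~3 costs at most $\st_d(R)$, which is at most the length of the tree found in Step~2. This is $O(\log^{12}n\log h)\,\mathrm{OPT}$. Summing over the $q$ demands completes the proof.
\end{proof}

For $0<\epsilon\le1$, rounding each demand down to a number of the form $\lceil(1+\epsilon)^j\rceil$ leaves $O(\epsilon^{-1}\log n)$ distinct values. So arbitrary demands can be met up to a factor $1+\epsilon$ at cost $O(\epsilon^{-1}\log^{13}n\log h)\,\mathrm{OPT}$.

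\begin{proof}[Proof of Corollary~\ref{cor:apps}]
(a) By~\cite{FRT04}, one can sample a tree whose distances dominate $2d$ and have expectation $O(\log n)\,d$. The upper bound follows by mapping each edge of an optimal Steiner tree in $d$ to its path in $\mathcal T$. For the lower bound, a tour around the subtree spanning $R+r$ shows that twice its weight is at least $\st_{2d}(R)\ge2\opt(R)$.

(b) Restrict $d$ to $r$ and the given vertices that lie in $U$. This changes Steiner tree costs by a factor of at most $2$. Find a tree containing $r$ and $p$ other points with the constant-factor algorithm of~\cite{Garg05}, and apply Theorem~\ref{thm:metric} to these points.

(c) Charge $u\in R$ the amount $\sum_{(S,F):\,u\in S}(k-|F|)\,y(S,F)/|S\cap R|$. This does not increase when $R$ grows, and the charges sum to $\val_y(R)$.
\end{proof}

\section{Details of the Least Potentials}\label{app:pot}

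For an edge $e$, let $\psi_e(x)=(|x|-c_e)_+$. This function is convex and even.

\subsection{Flows and Level Sets}

A \emph{flow} from $C$ to $Z$ assigns numbers $f(a,b)=-f(b,a)\in[-1,1]$ to the edges and is conserved outside $C\cup Z$. Its value $|f|$ is the net amount leaving $C$, and its cost is $c(f)=\sum_{ab\in E}c_{ab}|f(a,b)|$. For every $\theta$-potential $\pi$,
\begin{equation}\label{eq:weak}
\theta|f|=\sum_{ab\in E}f(a,b)\bigl(\pi(a)-\pi(b)\bigr)\le c(f)+\En(\pi).
\end{equation}
The inequality holds edge by edge. It is tight on $ab$ exactly when
\begin{equation}\label{eq:cs}
f(a,b)\text{ is a subgradient of }\psi_{ab}\text{ at }\pi(a)-\pi(b).
\end{equation}

Minimum-cost flow duality~\cite{AMO93} states that $\min_\pi\En(\pi)=\max_f(\theta|f|-c(f))$. The restriction of $\pi$ to $[0,\theta]$ is harmless, since truncation does not increase energy. By integrality the maximum equals $\max_j(\theta j-\varphi_j)$. It is attained by a cheapest system of $\lambda_\theta(C,Z)$ edge-disjoint paths from $C$ to $Z$. For this flow and any optimal $\pi$, equality holds in \eqref{eq:weak}, so \eqref{eq:cs} holds on every edge.

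\begin{proof}[Proof of Lemma~\ref{lem:levels}]
Let $f$ be the flow just described.

(a) The set $S=\{\pi>t\}$ contains $C$ and avoids $Z$, so the net flow out of $S$ is $\lambda_\theta(C,Z)$. On an edge $ab$ with $a\in S$ and $b\notin S$ we have $\pi(a)>\pi(b)$. By \eqref{eq:cs}, $f(a,b)\ge0$, and $f(a,b)=1$ if the edge is steep. The claim follows.

(b) Only finitely many marginal costs are below $\theta'$. So we can choose $0<\theta''<\theta'$ with $\lambda_{\theta''}(C',Z')=\lambda_{\theta'}(C',Z')$. Let $\sigma$ be an optimal $\theta''$-potential for $(C',Z')$, and let $g$ be the corresponding flow, of value $\lambda_{\theta'}(C',Z')$. Put $t=\max_{Z'}\pi$ and $Y=\{\pi-\sigma>t\}$.

On $C'$ we have $\pi-\sigma\ge t+\theta'-\theta''>t$, and on $Z'$ we have $\pi-\sigma\le t$. So the net flow of $g$ out of $Y$ is $|g|$. If $a\in Y$ and $b\notin Y$, then $\pi(a)-\pi(b)>\sigma(a)-\sigma(b)$. Subgradients of a convex function are monotone, so \eqref{eq:cs} gives $f(a,b)\ge g(a,b)$ on every edge leaving $Y$. Finally, $f$ consists of $|f|$ paths, and each has net flow at most $1$ out of $Y$. Hence $|g|\le|f|$.
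\end{proof}

\subsection{Uncrossing}

For all functions $\pi,\sigma:V\to\mathbb R$ and all constants $a$,
\begin{equation}\label{eq:submod}
\En(a+\pi)=\En(a-\pi)=\En(\pi),\qquad
\En(\pi\wedge\sigma)+\En(\pi\vee\sigma)\le\En(\pi)+\En(\sigma).
\end{equation}
To see the inequality, fix an edge $e$ and let $x,x'$ be the differences of $\pi$ and $\sigma$ across it. The differences of $\pi\wedge\sigma$ and $\pi\vee\sigma$ lie between $x$ and $x'$ and have sum $x+x'$. Convexity of $\psi_e$ does the rest.

By \eqref{eq:submod}, the optimal $\theta$-potentials for $(C,Z)$ are closed under $\wedge$. They form a nonempty polytope, so the one that minimizes $\sum_v\pi(v)$ is pointwise least. It can be found by linear programming.

\begin{proof}[Proof of Lemma~\ref{lem:uncross}]
(a) Let $\pi'=\pi\wedge(\sigma+a)$ and $\sigma'=\sigma\vee(\pi-a)$. Since $\sigma+a\ge\theta$ on $C$, the function $\pi'$ is a $\theta$-potential for $(C,Z)$. Since $\pi$ vanishes on $Z'\subseteq Z$, the function $\sigma'$ is a $\theta$-potential for $(C',Z')$. As $\sigma'+a=\pi\vee(\sigma+a)$, \eqref{eq:submod} gives $\En(\pi')+\En(\sigma')\le\En(\pi)+\En(\sigma)$. So both new potentials are optimal. Since $\pi$ is least, $\pi\le\pi'\le\sigma+a$.

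(b) Put $\tau=2\theta-a\ge\theta$, and let $\pi'=\pi\wedge(\tau-\sigma)$ and $\sigma'=\sigma\wedge(\tau-\pi)$. By hypothesis, $\tau-\sigma\ge\theta$ on $C$ and $\tau-\pi\ge\theta$ on $C'$. So $\pi'$ and $\sigma'$ are $\theta$-potentials for $(C,Z)$ and $(C',Z')$ respectively. As $\tau-\sigma'=\pi\vee(\tau-\sigma)$, \eqref{eq:submod} again shows that both are optimal. Hence $\pi\le\pi'\le\tau-\sigma$.
\end{proof}

\section{Details of the Splitting Step}\label{app:split}

This section proves Lemma~\ref{lem:split}. We first choose sinks that make every ball of radius $\theta/2$ small. We then form the parts and show that each lies in such a ball.

\paragraph{Choosing the sinks:}
Call an ordered pair $(u,z)$ of distinct vertices of $T$ \emph{large} if
\[
\bigl|\{w\in T:\rho_{Z+z}(u,w)<\theta/2\}\bigr|>|T|/2 .
\]
The sets $\{\pi_{u,Z+z}>\theta/2\}$ and $\{\pi_{z,Z+u}>\theta/2\}$ are disjoint by Corollary~\ref{cor:geometry}. So $(u,z)$ and $(z,u)$ are never both large.

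Start with $L=T$ and $N=\emptyset$, and repeat the following while $L\ne\emptyset$. By averaging, some $z\in L$ has at most $(|L|-1)/2$ vertices $u\in L$ with $(u,z)$ large. Add $z$ to $N$, and replace $L$ by the set of these vertices $u$. The process ends with $|N|\le\ell$.

For every $u\in T\setminus N$ there is now some $z\in N$ with $(u,z)$ not large. Write $\rho=\rho_{Z\cup N}$. By monotonicity,
\begin{equation}\label{eq:small}
\bigl|\{w\in T:\rho(u,w)<\theta/2\}\bigr|\le|T|/2\qquad\text{for all }u\in T\setminus N .
\end{equation}

\paragraph{Forming the parts:}
Let $\Gamma$ be the undirected graph on $T\setminus N$ in which distinct $u,w$ are adjacent if $\min\{\rho(u,w),\rho(w,u)\}<\gamma$. Put $\epsilon=1/(2\ell)$ and $b=2\ell^2$.

While vertices remain, pick one of them, $x$. Let $B_i$ be the set of vertices within $i$ hops of $x$ in the remaining graph. Take the least $i$ with $|B_{i+1}|\le(1+\epsilon)|B_i|$. Output $B_i$ as a part with center $x$, and delete $B_{i+1}$. Since $2^{\epsilon i}\le(1+\epsilon)^i\le|B_i|\le n$, we have $i\le b$.

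No edge of $\Gamma$ joins two parts, which is (ii). At most $\epsilon|T|$ vertices are deleted without joining a part, which is (iii).

\paragraph{Bounding the size of a part:}
Fix a part with center $x$. We claim that for every path $x=w_0,w_1,\dots,w_i$ in $\Gamma$ there is $p\in T\setminus N$ with
\begin{equation}\label{eq:peak}
\rho(p,x)+\rho(p,w_i)\le i\gamma .
\end{equation}
For $i=0$ take $p=x$. Suppose that $p$ satisfies \eqref{eq:peak}, and let $w=w_{i+1}$.

If $\rho(w_i,w)<\gamma$, the same $p$ works for $i+1$ by the triangle inequality. Otherwise $\rho(w,w_i)<\gamma$, and confluence gives
\[
\min\{\rho(p,w),\rho(w,p)\}\le\rho(p,w_i)+\gamma .
\]
If $\rho(p,w)$ attains the minimum, we keep $p$. If not, we replace $p$ by $w$. This is valid because $\rho(w,w)=0$ and
\[
\rho(w,x)\le\rho(w,p)+\rho(p,x)\le\rho(p,w_i)+\gamma+\rho(p,x)\le(i+1)\gamma .
\]
The claim is proved.

Let $P=\{p\in T\setminus N:\rho(p,x)\le b\gamma\}$. For distinct $p,p'\in P$, draw an arc $p\to p'$ if $\rho(p,p')\le2b\gamma$. By confluence, any two vertices of $P$ are joined by an arc in at least one direction. A vertex $v$ of maximum out-degree reaches all of $P$ in at most two steps, as in a tournament~\cite{Landau53}. Indeed, a vertex not reached would have arcs to $v$ and to all out-neighbors of $v$, and so would have larger out-degree. Thus $\rho(v,p)\le4b\gamma$ for all $p\in P$.

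By \eqref{eq:peak}, every vertex $w$ of the part has some $p\in P$ with $\rho(p,w)\le b\gamma$. Hence
\[
\rho(v,w)\le5b\gamma=\tfrac{10}{24}\,\theta<\theta/2 .
\]
By \eqref{eq:small} applied to $v$, the part has at most $|T|/2$ vertices. This is (i), and the proof of Lemma~\ref{lem:split} is complete.\qed

\end{document}
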